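# Tight Closure and Plus Closure in Dimension Two from the Viewpoint of the Local Fundamental Group

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper connects a question of commutative algebra with the étale covers of a surface singularity. The question is when tight closure can be explained by finite extensions. We answer it for all excellent domains of dimension two, in terms of their local fundamental groups.

*The plus closure problem*

Let $R$ be a Noetherian domain of characteristic $p>0$ and let $I$ be an ideal. An element $f$ lies in the tight closure $I^*$ if there is $t\ne0$ with $tf^q\in I^{[q]}$ for all $q=p^e$. It lies in the plus closure $I^+$ if $f\in IS$ for some finite extension domain $S$. One has $I^+\subseteq I^*$, and Hochster asked whether equality holds.

Smith [Sm] proved equality for parameter ideals. Brenner proved it for homogeneous primary ideals in the cone over an elliptic curve, over any algebraically closed field ([Br1, Chapter 6], [Br2]). He then treated homogeneous ideals in all two-dimensional graded domains over $\mathbb F=\overline{\mathbb F}_p$ [Br3]. Dietz [Di] extended both results to non-homogeneous primary ideals in standard-graded rings.

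In the other direction, Brenner and Monsky [BM] showed that equality fails in the cone over a certain plane quartic in characteristic two, defined over a transcendental field. More quartics of this kind are given in [BNS]. The answer therefore depends on both the singularity and the field.

**Problem.** In which two-dimensional domains does $I^*=I^+$ hold for all ideals?

*The answer*

The *local fundamental group* $G$ of an excellent normal local domain of dimension two is the étale fundamental group of the punctured spectrum of its strict henselization. We call the domain *elementary* if every open subgroup $H\subseteq G$ has only finitely many continuous characters $\chi:H\to\mathbb F^\times$ with $H^1(H,\chi)\neq0$.

**Main Theorem** (5.2.3). *Let $R$ be an excellent two-dimensional domain of characteristic $p$. Then $I^*=I^+$ holds for all ideals of $R$ if and only if, at every singular point of the normalization of $R$, the residue field is algebraic over $\mathbb F_p$ or the local ring is elementary.*

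The case of algebraic residue fields is the easy part. The substance of the theorem is the dichotomy over all other fields. Over an algebraically closed field $K\ne\mathbb F$ it has the following explicit consequences.

- Equality holds for all ideals in every log canonical surface singularity, and in every singularity with finite local fundamental group (6.1.2). Cones over elliptic curves are a special case.
- For a normal graded ring, equality is decided by the sign of one rational number (6.2.2). In particular, **it holds in the cone over a smooth projective curve if and only if the genus is at most one.**
- A normal complex surface singularity is log canonical if and only if equality holds in its general reductions to such fields $K$ (6.3.1).

*Frobenius as a dynamical system*

As in [Br1], we replace an element of $I^*$ by a cohomology class of a vector bundle. There is no grading, so we work on the punctured spectrum. The relevant pairs of a bundle of fixed rank and a class form a constructible set, on which Frobenius acts with zero differential. Its periodic points are the cohomology classes of representations of $G$. We show that the periodic points control all other orbits.

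Several ideas come from earlier work.

- Periodic bundles are treated by the theorem of Lange and Stuhler [LS], as in [Br3].
- Esnault and Mehta [EM] used Hrushovski's theorem to find periodic bundles on projective varieties.
- The finite determinacy of Cohen–Macaulay modules goes back to Maranda, Dieterich and Yoshino; see [Yo] and [LW].
- Langer [La, Lemma 1.8] compares a Frobenius pull-back with its reflexive hull by factoring through free modules. The same device appears in 3.1.1.

## 1. Foundations

In this chapter we translate the two closures into statements about cohomology classes, and we identify the periodic classes. Throughout, $F$ is the absolute Frobenius and $q$ is a power of $p$. Representations are continuous and finite-dimensional over $\mathbb F$ or a finite subfield. A *primary counterexample* in a local domain is an ideal $I$, primary to the maximal ideal, with $I^*\ne I^+$.

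### 1.1. Classes on the punctured spectrum

**Situation 1.1.1.** Let $(R,\mathfrak m)$ be a complete normal local domain of dimension two and characteristic $p$, with punctured spectrum $U$. A *cover* is a finite extension $R\subseteq S$ of normal domains. Since $U$ is regular of dimension one, the map $U_S\to U$ of punctured spectra is flat. The cover is *quasi-étale* if this map is étale.

Vector bundles $\mathcal E$ on $U$ correspond to maximal Cohen–Macaulay modules $M=\Gamma(U,\mathcal E)$, and $H^1(U,\mathcal E)=H^2_{\mathfrak m}(M)$. A class $c\in H^1(U,\mathcal E)$ *dies on* $S$ if its pull-back to $U_S$ is zero. It is *tight* if some nonzero $t\in R$ annihilates $F^{e*}c$ for all $e\ge0$.

**Lemma 1.1.2.** *Let $I=(f_1,\dots,f_n)\neq0$, and consider the relation sequence $0\to\mathcal E\to\mathcal O_U^n\to I\mathcal O_U\to0$ with connecting map $\delta$. Then $I^*\subseteq\Gamma(U,I\mathcal O_U)$. For $f\in\Gamma(U,I\mathcal O_U)$, the class $\delta(f)$ is tight if and only if $f\in I^*$. It dies on a cover $S$ if and only if $f\in IS$.*

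*Proof.* The inclusion holds because ideals in the discrete valuation rings of $U$ are tightly closed. By flatness, the sequence pulls back under $F^e$ and under $U_S\to U$ to the relation sequences of $I^{[q]}$ and $IS$. Now use the long exact sequences, together with $\Gamma(U,\mathcal O)=R$ and $\Gamma(U_S,\mathcal O)=S$. ∎

**Lemma 1.1.3.** *Suppose that $R$ contains an infinite field $k$. Suppose that a quasi-étale cover $S$ carries a tight class which dies on no cover of $S$. Then $R$ has a primary counterexample.*

*Proof.* Let $c\in H^1(U_S,\mathcal G)$ be the class and let $\rho:U_S\to U$ be the projection. Regard $c$ as a class of $\mathcal E=\rho_*\mathcal G$. Since $\rho$ is étale, $\rho_*$ commutes with $F^*$, so $c$ is tight over $R$. The map $\rho^*\rho_*\mathcal G\to\mathcal G$ sends its pull-back to the original class. Hence $c$ dies on no cover of $R$. After adding the summand $(\det\mathcal E)^{-1}$, we may assume that $\det\mathcal E$ is trivial. Let $r$ be the rank of $\mathcal E$.

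The annihilator $\mathfrak b$ of $c$ is $\mathfrak m$-primary, so $B=\mathfrak b\,\Gamma(U,\mathcal E^\vee)$ generates $\mathcal E^\vee$. We claim that $r+1$ elements of $B$ suffice. Choose $0\ne s_1\in B$. By avoiding finitely many proper $k$-subspaces, choose $s_2\in B$ nonzero at the zeros of $s_1$ and, if $r\geq 2$, generically independent of $s_1$. For $r=1$ we are done. For $r\ge2$ the two sections are dependent at only finitely many points, so $s_1+\lambda s_2$ vanishes nowhere for almost all $\lambda\in k$. Pass to the quotient by this section and use induction.

The kernel of the resulting surjection $\mathcal O_U^{r+1}\to\mathcal E^\vee$ is trivial, by determinants. Dualizing gives
$$0\to\mathcal E\to\mathcal O_U^{r+1}\xrightarrow{\,f_0,\dots,f_r\,}\mathcal O_U\to0 .$$
As $\mathfrak b c=0$, the class $c$ maps to zero in $H^1(U,\mathcal O_U^{r+1})$. Thus $c=\delta(f)$ with $f\in R$. The ideal $I=(f_0,\dots,f_r)$ is $\mathfrak m$-primary, and $f\in I^*\setminus I^+$ by 1.1.2. ∎

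### 1.2. Periodic classes

**Situation 1.2.1.** In Situation 1.1.1, suppose that the residue field $K$ is algebraically closed, and identify it with the coefficient field. Put $G=\pi_1(U)$. We fix parameters $x,y$ with two properties.

(A) They annihilate every tight class of every vector bundle on $U$.

(B) They annihilate $\operatorname{Ext}^1_R(M,N)$ for all maximal Cohen–Macaulay $M$ and all finitely generated $N$. In particular, $x\cdot\mathrm{id}_M$ and $y\cdot\mathrm{id}_M$ factor through finite free modules.

Parameters with (B) exist in every complete equicharacteristic Cohen–Macaulay isolated singularity with perfect residue field ([Yo, Chapter 6], [LW, Chapter 15]).

Suitable powers of them satisfy (A). Indeed, $R$ is $F$-finite and $U$ is regular. By [HH1, Theorem 3.4 and its proof], every nonzero element of $\mathfrak m$ therefore has a power $t'$ with the following property: for each $t\ne0$ there are $q$ and an $R$-linear map $R^{1/q}\to R$ sending $t^{1/q}$ to $t'$. Applying this map to $tF^{e*}c=0$ gives $t'c=0$.

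A pair $(\mathcal E,c)$ is *periodic* if $(F^{e*}\mathcal E,F^{e*}c)\cong(\mathcal E,c)$ for some $e\geq1$. A representation $V$ of $G$ over $\mathbb F_q$ is a local system on $U$. It defines a vector bundle $\mathcal E_V=V\otimes_{\mathbb F_q}\mathcal O_U$ with the $q$-linear endomorphism $\tau(v\otimes a)=v\otimes a^q$.

**Lemma 1.2.2.** *In Situation 1.2.1 the following hold.*

(i) *The natural map $H^1(G,V)\to H^1(U,\mathcal E_V)$ is injective. Its image is finite and consists of the $\tau$-fixed classes. These are periodic and tight.*

(ii) *Every periodic pair arises in this way.*

(iii) *Distinct characters of $G$ give non-isomorphic line bundles.*

*Proof.* (i) On the étale site there is the exact sequence
$$0\to V\to\mathcal E_V\xrightarrow{1-\tau}\mathcal E_V\to0 .$$
Let $M=\Gamma(U,\mathcal E_V)$. The map $1-\tau$ is bijective on $\mathfrak mM$ by completeness. It is surjective on $M/\mathfrak mM$ because $K$ is algebraically closed. Hence it is surjective on $M$, and $H^1(G,V)$ is identified with the $\tau$-fixed classes.

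A fixed class is periodic. Its Frobenius pull-backs have only finitely many different annihilators, so it is tight. By (A) it lies in the finite-dimensional $K$-space of classes killed by $x$ and $y$. Fixed classes which are independent over $\mathbb F_q$ are independent over $K$, which gives finiteness.

(ii) A vector bundle with an isomorphism $F^{e*}\mathcal E\cong\mathcal E$ has the form $(\mathcal E_V,\tau)$ ([Ka1, Proposition 4.1.1], [LS]). Now apply (i).

(iii) This follows from the Kummer sequence, since units of $R$ have roots of every order prime to $p$. ∎

## 2. Orbits of maps with zero differential

This chapter is independent of tight closure. A variety is a reduced scheme of finite type over an algebraically closed field $K$ of characteristic $p$. We identify it with its set of $K$-points.

### 2.1. Periodic points

We use Hrushovski's theorem in the following form [Va, Theorem 0.1]. Let $Z$ be a geometrically irreducible variety over $\mathbb F_q$, let $W\subseteq Z$ be dense and open, and let $\varphi:W\to Z$ be dominant. Then $\varphi(w)=\mathrm{Fr}_q^n(w)$ for some $n\ge1$ and some $w\in W(\mathbb F)$.

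**Proposition 2.1.1.** *Let $Z$ be an irreducible variety over $K$, let $W\subseteq Z$ be dense and open, and let $\varphi:W\to Z$ be a dominant morphism with zero differential. Then every dense open subset of $W$ contains a whole periodic orbit.*

*Proof.* Replace $Z$ by a smooth affine open part $Z'$ of the given subset, and $W$ by $Z'\cap\varphi^{-1}(Z')$. Spread everything out over a finitely generated $\mathbb F_p$-algebra $D\subseteq K$. We may assume that $Z$ is smooth over $D$ with geometrically irreducible fibres, that $\varphi$ is dominant on each fibre, and that its relative differential is zero.

On a closed fibre, choose $w$ as in Hrushovski's theorem. Since $\varphi$ commutes with $\mathrm{Fr}_q$, we have $\varphi^j(w)=\mathrm{Fr}_q^{nj}(w)$ for all $j$. Thus $w$ has a periodic orbit in $W$, say of period $l$.

Consider the fixed scheme of $\varphi^l$ on the open set where this iterate is defined. It is nonempty. It is étale over $D$, because $1-d\varphi^l=1$. Hence it meets the generic fibre and has a point over $K$. ∎

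### 2.2. Orbits in constructible sets

Let $\Lambda$ be a constructible subset of a variety. A map from $\Lambda$ to a variety is a *piecewise morphism* if $\Lambda$ is a finite union of smooth locally closed subvarieties on which the map is a morphism. It is *inseparable* if these morphisms can be chosen with zero differential.

By Noetherian induction, both properties can be tested on a dense open part of each irreducible locally closed subset of $\Lambda$. A composite of piecewise morphisms is again one, and it is inseparable if one factor is.

**Situation 2.2.1.** Let $\Lambda$ be a constructible subset of a variety $Y$, and let $\Phi:\Lambda\to Y$ be an inseparable piecewise morphism. An *orbit in* $\Lambda$ is a sequence $z,\Phi z,\Phi^2z,\dots$ with all its terms in $\Lambda$.

**Lemma 2.2.2.** *Let $\Sigma\subseteq\Lambda$ be nonempty with $\Phi(\Sigma)\subseteq\Sigma$. Then there are an irreducible closed set $Z\subseteq Y$, a smooth dense open set $W\subseteq Z$ and $m\ge1$ such that:*

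(i) *$\Phi^j(W)\subseteq\Lambda$ for $0\le j\le m$, and $\Sigma\cap W$ is dense in $W$;*

(ii) *$\varphi=\Phi^m|_W$ is a dominant morphism $W\to Z$ with zero differential.*

*If all the sets $\Phi^j(\Sigma)$ are infinite, one can take $\dim Z>0$.*

*Proof.* The closures of the sets $\Phi^j(\Sigma)$ decrease. Replacing $\Sigma$ by one of these sets, we may assume that $\Phi(\Sigma)$ is dense in $\overline\Sigma$. Let $Z_1,\dots,Z_s$ be the components of $\overline\Sigma$ of maximal dimension $d$. Under the last hypothesis, $d>0$.

Since $\Lambda$ is constructible, each $Z_i$ has a smooth dense open subset $W_i\subseteq\Lambda$ on which $\Phi$ is a morphism with zero differential. By density, $\Phi(W_i)\subseteq\overline\Sigma$. The points of $\Sigma$ outside the $W_i$ are mapped into a constructible set of dimension less than $d$. Hence every $Z_j$ is dominated by some $W_i$. So $\Phi$ permutes the $Z_i$ by dominant rational maps. Take $Z=Z_1$ and $m=s!$, and shrink $W_1$. ∎

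**Proposition 2.2.3.** *If there is no periodic orbit in $\Lambda$, then there is $e$ such that no point $z$ has $z,\Phi z,\dots,\Phi^ez$ all in $\Lambda$.*

*Proof.* The points of a given period form a constructible set. We may therefore enlarge $K$ and assume it uncountable. The points satisfying the stated condition for a given $e$ form a decreasing sequence of constructible sets. If all these sets are nonempty, they have a common point. Its orbit lies in $\Lambda$, and 2.2.2 and 2.1.1 then give a periodic orbit. ∎

**Proposition 2.2.4.** *Let $\Lambda_0$ be another constructible set. Let $\pi:\Lambda\to\Lambda_0$ and $\Phi_0:\Lambda_0\to\Lambda_0$ be piecewise morphisms with $\pi\Phi=\Phi_0\pi$ wherever both sides are defined. Consider the following statements.*

(a) *$\pi$ takes infinitely many values on a single orbit in $\Lambda$.*

(b) *$\pi$ takes infinitely many values on the union of the periodic orbits in $\Lambda$.*

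*Then* (a) *implies* (b). *If $K\ne\mathbb F$, then* (b) *implies* (a).

*Proof.* Under (a), let $\Sigma$ be the given orbit; $\pi$ is injective on it. Under (b), let $\Sigma$ be a union of infinitely many periodic orbits with pairwise disjoint images under $\pi$. This is possible because the images are periodic orbits of $\Phi_0$.

In both cases $\pi|_\Sigma$ has finite fibres, and 2.2.2 gives $\varphi:W\to Z$ with $\dim Z>0$. After shrinking $W$, the map $\pi|_W$ is a morphism. It is nonconstant, since $\Sigma\cap W$ is infinite. By 2.1.1 the periodic orbits in $W$ are dense. This proves that (a) implies (b).

For the converse, let $Z_0$ be the closure of $\pi(W)$. The map $\varphi_0=\Phi_0^m$ induces a dominant rational self-map of $Z_0$. It is therefore a quasi-finite morphism on a dense open set $W_0\subseteq Z_0$. Shrink $W$ so that $\pi(W)\subseteq W_0$. By 2.1.1 choose a periodic point $z$ whose $\varphi$-orbit lies in $W$. Let $l$ be its period and put $\psi=\varphi^l$.

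Since $K\neq\mathbb F$, it has a nontrivial non-archimedean absolute value. Use affine coordinates centred at $z$. As $d\psi=0$, we have $\|\psi(w)\|\le\gamma\|w\|^2$ near $z$, for some constant $\gamma$. Thus a sufficiently small ball $\Omega$ around $z$ has these properties:

- $\psi(\Omega)\subseteq\Omega$, and the $\varphi$-orbits of its points stay in $W$.
- $\psi^j(w)\to z$ for every $w\in\Omega$.
- If $w\in\Omega$ and $\pi(w)\neq\pi(z)$, then $\pi(\psi(w))\ne\pi(z)$.

The last property holds because $\pi(z)$ is isolated in its fibre under $\varphi_0^l$.

As $K$ is algebraically closed, $\Omega$ is Zariski dense in $W$. So it contains a point $w$ with $\pi(w)\ne\pi(z)$. The points $\pi(\psi^jw)$ converge to $\pi(z)$ without reaching it. Hence the orbit of $w$ satisfies (a). ∎

## 3. Frobenius on the space of cohomology classes

We work in Situation 1.2.1 and show that Chapter 2 applies to the Frobenius pull-back of pairs $(\mathcal E,c)$.

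### 3.1. Truncations

Put $\mathfrak a_j=(x^j,y^j)$, and write $N_j=N/\mathfrak a_jN$ for a module $N$. Then $H^2_{\mathfrak m}(N)=\varinjlim N_j$, where the transition maps are multiplication by $xy$.

A maximal Cohen–Macaulay module $M$ is free over $A=K[[x,y]]$. Hence $M_j$ is identified with the submodule of $H^2_{\mathfrak m}(M)$ killed by $\mathfrak a_j$.

**Lemma 3.1.1.** *Let $N$ be a finitely generated module over a cover $S$ of $R$. Suppose that $x^b\,\mathrm{id}_N$ and $y^b\,\mathrm{id}_N$ factor through finite free $S$-modules. Then:*

(i) *the image of $N_{j+b}$ in $H^2_{\mathfrak m}(N)$ contains every class killed by $\mathfrak a_j$;*

(ii) *the maps $N_j\to H^2_{\mathfrak m}(N)$ and $N_j\to N_{j+2b}$ have the same kernel.*

*Proof.* The map $\iota:N\to N^{\vee\vee}$ is an isomorphism on $U_S$, and hence on $H^2_{\mathfrak m}$. Maps from $N$ to free modules extend to $N^{\vee\vee}$. So there are maps $\sigma_x,\sigma_y:N^{\vee\vee}\to N$ whose composites with $\iota$, in either order, are $x^b$ and $y^b$. In particular $x^b$ kills the kernel and the cokernel of $\iota$.

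A class killed by $\mathfrak a_j$ is represented at level $j+b$ by an element of $(xy)^bN^{\vee\vee}\subseteq\iota(N)$. This gives (i).

For (ii), suppose that $w\in N$ and $\iota(w)=x^ju+y^jv$. Then
$$(xy)^bw-x^{j+b}\sigma_y(u)-y^{j+b}\sigma_x(v)\in\ker\iota .$$
Multiplying by $(xy)^b$ gives $(xy)^{2b}w\in\mathfrak a_{j+2b}N$. ∎

Let $\mathcal M_r$ be the set of isomorphism classes of pairs $(\mathcal E,c)$ with $\operatorname{rk}\mathcal E=r$ and $xc=yc=0$. The *truncation* of such a pair is $(M_6,c)$, where $M=\Gamma(U,\mathcal E)$. Here $c=(xy)^5v\in M_6$, with $v$ determined modulo $\mathfrak a_1$.

**Lemma 3.1.2.** *Pairs in $\mathcal M_r$ with isomorphic truncations are isomorphic.*

*Proof.* An isomorphism $(M_6,c)\cong(M_6',c')$ gives a surjection $\theta:M\to M'_2$ with $\theta(v)\equiv v'$ modulo $\mathfrak a_1$.

Put $N=M'/x^2M'$. The obstruction to lifting $\theta$ to $N$ lies in $\operatorname{Ext}^1(M,N)$. The obstruction to lifting its reduction modulo $y$ is $y$ times this element, so it vanishes by (B). The same argument with $x$ then gives a map $M\to M'$ congruent to $\theta$ modulo $\mathfrak a_1$. This map is surjective by Nakayama's lemma, hence bijective by rank. It sends $c$ to $c'$. ∎

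### 3.2. The parameter space

**Proposition 3.2.1.** *The set $\mathcal M_r$ can be identified with a constructible subset of a variety $Y$ so that the following hold.*

(i) *There is an inseparable piecewise morphism $\Phi:\mathcal M_r\to Y$. The point $\Phi(\mathcal E,c)$ lies in $\mathcal M_r$ exactly when $x$ and $y$ kill $F^*c$, and it then equals $(F^*\mathcal E,F^*c)$.*

(ii) *For each cover $S$, the pairs which die on $S$ form a constructible set.*

(iii) *The map $\pi(\mathcal E,c)=(\mathcal E,0)$ is a piecewise morphism.*

*Proof.* Put $n=r\dim_KR/\mathfrak a_6$. Let $\widetilde Y$ be the affine variety of pairs consisting of an $R/\mathfrak a_6$-module structure on $K^n$ and a vector. Isomorphism classes are the orbits of $\mathrm{GL}_n$.

By Rosenlicht's theorem [Ro], an irreducible $\mathrm{GL}_n$-variety has a dense stable open subset with a geometric quotient, whose function field is the field of invariants. A field is separable over the fixed field of a group of automorphisms, so the quotient map is smooth after shrinking. By Noetherian induction, $\widetilde Y$ is a finite disjoint union of stable locally closed sets $\widetilde Y_i$, with smooth surjections $\widetilde Y_i\to Y_i$ whose fibres are the orbits. Put $Y=\coprod Y_i$. By 3.1.2, truncation embeds $\mathcal M_r$ in $Y$.

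An invariant piecewise morphism on a stable constructible subset of $\widetilde Y$ descends to a piecewise morphism, and inseparability is preserved. To see this, let $Z\subseteq Y_i$ be irreducible and locally closed. Its preimage $\widetilde Z$ is integral, and $K(\widetilde Z)/K(Z)$ is separable. A rational function constant on the fibres is purely inseparable over $K(Z)$, so it belongs to $K(Z)$. By separability, its differential vanishes on $Z$ if it vanishes on $\widetilde Z$. We may therefore work on $\widetilde Y$, where (iii) is clear.

Next we show that $\mathcal M_r$ is constructible. Let $d$ be the rank of $R$ over $A$. A pair is given by an $A$-algebra map $R\to\operatorname{Mat}_{rd}(A)$ and a vector $v\in A^{rd}$. These are the solutions of a finite system of polynomial equations over $A$. By strong approximation [PP], there is $j$ such that every solution modulo $\mathfrak a_j$ agrees modulo $\mathfrak a_6$ with a true solution. Thus $\mathcal M_r$ is the image of the variety of solutions modulo $\mathfrak a_j$, and Chevalley's theorem applies.

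For (ii), apply 3.1.1 to $N=M\otimes_RS$ with $b=1$. The class dies on $S$ if and only if $(xy)^2v\otimes1=0$ in $M_3\otimes_RS$. This is a constructible condition on the truncation.

For (i), apply 3.1.1 to $N=F^*M$ with $b=p$. It shows that $(N^{\vee\vee})_6$ is the submodule killed by $\mathfrak a_6$ in
$$\operatorname{im}\,(N_{6+p}\longrightarrow N_{6+3p}).$$
The class $F^*c$ is the image there of $v\otimes1\in N_p$. Since $6+3p\le6p$, all the $N_j$ which occur are quotients of $N_{6p}=F^*(M_6)$. If $F^*c$ is killed by $\mathfrak a_1$, we obtain the truncation of $(F^*\mathcal E,F^*c)$ in three steps.

1. Solve the linear equations $(xy)^5v=c$ in $M_6$.
2. Raise to the $p$-th power the coordinates of $v$ and the entries of the matrices which define $M_6$. This gives a presentation of $F^*(M_6)$ over $R/\mathfrak a_{6p}$, together with the element $v\otimes1$.
3. Form the quotients, the image and the annihilator described above, and choose a basis.

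Steps 1 and 3 are piecewise morphisms by Cramer's rule. Step 2 has zero differential. The same computation shows that the condition $\mathfrak a_1F^*c=0$ is constructible. Where this condition fails, let $\Phi$ take a fixed value in $Y\setminus\mathcal M_r$. ∎

By (A), **a pair has its whole orbit in $\mathcal M_r$ if and only if its class is tight.**

## 4. The fundamental group of an elementary singularity

We remain in Situation 1.2.1. We show that an elementary ring has a single cover which kills all periodic classes of a given rank.

### 4.1. Exceptional curves

Let $S$ be a quasi-étale cover. Choose a resolution $X\to\operatorname{Spec}S$ whose reduced closed fibre $C$ is a curve with simple normal crossings. Let $g_i$ be the genera of the components $C_i$, and let $b$ be the first Betti number of the dual graph. The number $h(S)=b+\sum g_i$ is independent of the resolution.

Since $X$ is normal and proper over the complete ring $S$, there is a surjection
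$$\pi_1(U_S)\to\pi_1(X)=\pi_1(C).$$
The last group is the free profinite product of the groups $\pi_1(C_i)$ and a free profinite group of rank $b$.

**Lemma 4.1.1.** *If $h(S)\ge2$ for some quasi-étale cover $S$, then $R$ is not elementary.*

*Proof.* Inflation is injective on $H^1$. So it suffices to find a quotient of $\pi_1(C)$ with infinitely many characters having nonzero $H^1$.

If all $g_i\le1$, then $\pi_1(C)$ maps onto the free profinite product of two copies of $\mathbb Z_\ell$, for a prime $\ell\ne p$. Take any character which is nontrivial on both factors. Its cocycles form a two-dimensional space, and its coboundaries form a one-dimensional space.

Otherwise, let $C_0$ be a component of genus $g\geq2$, with Jacobian $J$. Put $\mathcal B=F_*\mathcal O_{C_0}/\mathcal O_{C_0}$. Raynaud's theorem [Ra, Théorème 4.1.1] states that $H^0(C_0,\mathcal B\otimes\mathcal L)=0$ for $\mathcal L$ in a dense open set $W\subseteq J\setminus\{0\}$. For these $\mathcal L$, the Frobenius map $H^1(\mathcal L)\to H^1(\mathcal L^p)$ is injective. Both spaces have dimension $g-1>0$.

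Apply 2.1.1 to multiplication by $p$ on $J$. We get infinitely many $\mathcal L$ with $\mathcal L^q\cong\mathcal L$ for some $q>1$ and with all $\mathcal L^{p^j}$ in $W$. Each comes from a character $\chi$ of $\pi_1(C_0)$. The map $\tau$ is bijective on $H^1(\mathcal L)$, so it has a nonzero fixed vector. The sequence $0\to\chi\to\mathcal L\to\mathcal L\to0$ now gives $H^1(\pi_1(C_0),\chi)\ne0$. ∎

**Lemma 4.1.2.** *If $h(S)\le1$ for all quasi-étale covers $S$, then $G$ has an open prosolvable subgroup.*

*Proof.* We claim that a finite quotient $\Gamma$ of $G$ has at most one nonabelian composition factor. Let $S$ be the corresponding Galois cover, and choose the resolution $\Gamma$-equivariantly.

The dual graph is a tree or has exactly one cycle. In the first case $\Gamma$ preserves a vertex or an edge. In the second it acts on the cycle through a dihedral group. Either way, a normal subgroup $\Gamma'$ with solvable quotient preserves a component $C_0$, whose genus is at most one.

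The kernel of $\Gamma'\to\operatorname{Aut}(C_0)$ is the inertia group of a discrete valuation. It is an extension of a cyclic group by a $p$-group, so it is solvable. The automorphism group of a curve of genus one is solvable. By Dickson's classification, a finite subgroup of $\mathrm{PGL}_2(K)$ has at most one nonabelian composition factor. This proves the claim.

Choose $\Gamma$ with the largest possible number of nonabelian composition factors. Then the kernel of $G\to\Gamma$ is prosolvable. ∎

### 4.2. Killing cohomology uniformly

**Proposition 4.2.1.** *Suppose that $R$ is elementary, and let $r\geq1$. There is an open subgroup $H_r\subseteq G$ such that restriction $H^1(G,V)\to H^1(H_r,V)$ is zero for every representation $V$ of dimension $r$.*

*Proof.* We first note that $\operatorname{Hom}(H,\mathbb Z/\ell)$ is finite for every open subgroup $H$ and every prime $\ell$. For $\ell=p$ this is 1.2.2(i). For $\ell\ne p$, take a resolution of the cover belonging to $H$. Ramification along the exceptional components maps our group to a finite group. By purity the kernel is $H^1(C,\mathbb Z/\ell)$, which is finite.

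By 4.1.1 and 4.1.2, $G$ has an open prosolvable subgroup $G'$. An open normal subgroup of $G'$ of bounded index is reached by a chain of bounded length, each step being normal of bounded prime index. Hence $G'$ has only finitely many open subgroups of each index.

We may take $V$ over $\mathbb F$. By Mal'cev's theorem [We, Theorem 3.6], a solvable subgroup of $\mathrm{GL}_r(\mathbb F)$ has a triangularizable subgroup of index bounded in terms of $r$. Thus there is one open subgroup $H_0\subseteq G'$ on which every $V$ of dimension $r$ is triangularizable.

We define $H_1\supseteq\dots\supseteq H_r$ inductively. The space $\bigoplus_\chi H^1(H_i,\chi)$ is finite-dimensional, by the hypothesis and 1.2.2(i). Every class vanishes on some open subgroup. So we can choose an open subgroup $H_{i+1}\subseteq H_i$ on which all these classes vanish.

Let $0=V_0\subset\dots\subset V_r=V$ be an $H_0$-stable flag, and let $c\in H^1(H_0,V)$. Its image in $H^1(H_0,V/V_{r-1})$ vanishes on $H_1$. So $c|_{H_1}$ comes from $H^1(H_1,V_{r-1})$. After $r$ such steps we get $c|_{H_r}=0$. ∎

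## 5. Tight closure and plus closure

### 5.1. Algebraically closed residue fields

**Theorem 5.1.1.** *In Situation 1.2.1 the following hold.*

(i) *If $R$ is elementary, then for every $n$ there is a cover $T$ such that $I^*=IT\cap R$ for all ideals $I$ with $n$ generators.*

(ii) *If $K=\mathbb F$, then $I^*=I^+$ for all ideals $I$.*

(iii) *If $R$ is not elementary and $K\ne\mathbb F$, then $R$ has a primary counterexample.*

*Proof.* (i) Principal ideals are tightly closed, so let $r=n-1\ge1$. Let $S$ be the quasi-étale cover belonging to the group $H_r$ of 4.2.1. Let $\Lambda\subseteq\mathcal M_r$ be the constructible set of pairs which do not die on $S$. By 1.2.2(ii) it contains no periodic orbit. Choose $e$ as in 2.2.3.

The orbit of a tight pair $(\mathcal E,c)$ stays in $\mathcal M_r$, and one of its first $e+1$ terms is outside $\Lambda$. Hence $F^{e*}c$ dies on $S$. This means that $c$ dies on the cover $T=S^{1/p^e}$. By 1.1.2 we get $I^*\subseteq IT\cap R\subseteq I^+\subseteq I^*$.

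(ii) The finitely many pieces of $\Phi$ are defined over a finite field, so every orbit is finite. Thus a tight class has a periodic Frobenius pull-back. By 1.2.2(ii), this pull-back comes from some $H^1(G,V)$ and dies on a quasi-étale cover. Now apply 1.1.2.

(iii) Let $H\subseteq G$ be an open subgroup with infinitely many characters having nonzero $H^1$. Let $S$ be its quasi-étale cover, and form $\mathcal M_1$ for the ring $S$. Let $\Lambda$ and $\Lambda_0$ be the sets of pairs $(\mathcal L,c)\in\mathcal M_1$ with $c\ne0$ and with $c=0$, respectively. We use 2.2.4 with $\pi(\mathcal L,c)=(\mathcal L,0)$ and $\Phi_0=\Phi|_{\Lambda_0}$.

By 1.2.2, infinitely many line bundles occur in periodic orbits in $\Lambda$. Since $K\ne\mathbb F$, Proposition 2.2.4 gives a pair $(\mathcal L,c)$ whose orbit lies in $\Lambda$ and involves infinitely many line bundles. The class $c$ is tight. By 1.1.3 it remains to show that $c$ dies on no cover of $S$.

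Suppose that $c$ dies on $T$. Then its whole orbit lies in the constructible set $\Lambda_T\subseteq\Lambda$ of pairs dying on $T$. Apply the other implication of 2.2.4 to $\Lambda_T$. By 1.2.2(ii), we obtain infinitely many characters $\chi$ of $H$, each with a nonzero class in $H^1(H,\chi)$ which maps to zero in $H^1(U_T,\mathcal E_\chi)$. By 1.2.2(i) for the ring $T$, these classes already vanish in $H^1(\pi_1(U_T),\chi)$.

The image of $\pi_1(U_T)\to H$ is open, so it contains an open normal subgroup $H'$ of $H$. Since inflation is injective, our classes vanish on $H'$. They therefore come from $H^1(H/H',\chi^{H'})$. This group is zero unless $\chi$ is trivial on $H'$. But the finite group $H/H'$ has only finitely many characters, a contradiction. ∎

### 5.2. Excellent domains

We say that a domain *has* (P) if $I^*=I^+$ for all its ideals. If $R\subseteq R'$ is an integral extension of Noetherian domains and $R'$ has (P), then so does $R$, because the two rings have the same absolute integral closure $R^+$.

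The local fundamental group is unchanged by purely inseparable extensions and by completion [El].

**Lemma 5.2.1.** *Let $R$ be an excellent normal local domain of dimension two, and let $R_1$ be the completion of its strict henselization $R^{sh}$.*

(i) *If $R_1$ has* (P), *then so does $R$.*

(ii) *If $R$ has infinite residue field and $R_1$ has a primary counterexample, then so does $R$.*

*Proof.* (i) Let $I=(f_1,\dots,f_n)$ and $f\in I^*$. Then $f=\sum s_if_i$, where $s_i$ is a root of a monic polynomial $g_i$ over $R_1$. Consider the product of the elements $f-\sum s_i'f_i$ over all tuples of roots $s_i'$ of the $g_i$. Its vanishing is a polynomial equation over $R$ in the coefficients of the $g_i$.

Artin approximation holds for the excellent henselian ring $R^{sh}$ [Po], so this equation has a solution there. Hence $f\in I(R^+)_{\mathfrak n}$ for a maximal ideal $\mathfrak n$ of $R^+$. As $R$ is normal, all these maximal ideals are conjugate over $R$. Therefore $f\in IR^+$.

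(ii) Let $f\in I^*\setminus I^+$ in $R_1$, with $I$ primary. The ring $R_1$ is the completion of the union of the finite étale local extensions $R'$ of $\widehat R$. After changing $f$ by an element of $I$, both $I$ and $f$ come from one such $R'$.

A power of any nonzero element of the maximal ideal of $R$ is a test element of $R_1$ [HH2, Theorem 6.1]. By faithful flatness we obtain a counterexample in $R'$. By 1.1.2 and 1.1.3, $\widehat R$ has a primary counterexample. The same test element argument descends it to $R$. ∎

**Proposition 5.2.2.** *Let $R$ be an excellent normal local domain of dimension two, with residue field $k$. If $R$ is elementary or $k$ is algebraic over $\mathbb F_p$, then $R$ has* (P). *Otherwise it has a primary counterexample.*

*Proof.* By 5.2.1 we may assume that $R$ is complete and $k$ is separably closed. Write $R$ as a finite extension of $k[[x,y]]$, and put
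$$A_j=k^{1/p^j}[[x,y]],\qquad A'=\bigcup_jA_j .$$
The transition maps are flat, and $x,y$ generate every maximal ideal. So $A'$ is a regular Noetherian local ring (EGA $0_{\mathrm{III}}$, 10.3.1.3). It is generated over its $p$-th powers by finitely many monomials, hence it is excellent by Kunz's theorem.

Let $R'$ be the normalization of the compositum $R\cdot A'$ in the perfect closure of $R$. It is finite and free over $A'$, and purely inseparable over $R$. So it has the same local fundamental group as $R$, and its residue field is $\bar k$. By 5.1.1 and 5.2.1, the proposition holds for $R'$. Property (P) descends from $R'$ to $R$.

Suppose that $R'$ has a primary counterexample $f\in I^*\setminus I^+$, with multiplier $t$. Fix an $A'$-basis of $R'$. For large $j$, its $A_j$-span $R_j$ is a ring containing $f$, $t$ and generators of $I$. Since $R'=R_j\otimes_{A_j}A'$ is faithfully flat over $R_j$, the relations $tf^q\in I^{[q]}$ hold in $R_j$. Moreover $R_j\subseteq R^{1/q_0}$ for some $q_0$. These data therefore give a primary counterexample in $R^{1/q_0}$, which is isomorphic to $R$. ∎

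**Theorem 5.2.3.** *Let $R$ be an excellent two-dimensional domain of characteristic $p$, with normalization $R'$. The following are equivalent.*

(i) *$I^*=I^+$ for every ideal $I$ of $R$.*

(ii) *At every singular point of $R'$, the residue field is algebraic over $\mathbb F_p$ or the local ring is elementary.*

*Proof.* Assume (ii). By 5.2.2 all local rings of $R'$ have (P). Membership in the plus closure is a local condition, so $R'$ has (P). Hence so does $R$.

Suppose that (ii) fails at $\mathfrak n$. By 5.2.2 there are an $\mathfrak n$-primary ideal $I=(f_1,\dots,f_n)$ of $R'$ and elements $f\notin I^+$ and $t\ne0$ of $R'$ with
$$tf^q\in I^{[q]}R'_{\mathfrak n}\cap R'=I^{[q]}\quad\text{for all }q.$$
Choose $u\ne0$ in the conductor, and put $J=(uf_1,\dots,uf_n)\subseteq R$. Then $ut\,(uf)^q\in J^{[q]}$ for all $q$, so $uf\in J^*$. On the other hand $uf\notin J^+$, because $R^+$ is a domain. ∎

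## 6. Explicit criteria

In this chapter $K$ is algebraically closed of characteristic $p$. We evaluate the criterion for three classes of singularities.

### 6.1. Log canonical singularities

In every characteristic, a log canonical surface singularity is rational, simple elliptic or a cusp [Ko, §3.3]. In the last two cases the exceptional curve of the minimal resolution is, respectively, an elliptic curve or a cycle of rational curves, possibly a single nodal curve. Its components then have log discrepancy zero. A rational singularity has finite divisor class group [Li, §17].

**Proposition 6.1.1.** *In Situation 1.2.1, a log canonical ring is elementary.*

*Proof.* Let $S\subseteq S'$ be a quasi-étale cover with $S$ log canonical. Let $w$ be an exceptional divisorial valuation of $S'$, with ramification index $e$ and different exponent $d$ over $S$. The Hurwitz formula for log discrepancies reads
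$$a_{S'}(w)=e\,a_S(w|_S)+(d-e+1).$$
The last term is nonnegative, and it vanishes only if $w$ is tamely ramified. Thus $S'$ is log canonical, and every $w$ with $a_{S'}(w)=0$ is tame over $S$.

Since all quasi-étale covers of $R$ are log canonical, it suffices to check the defining condition for $H=G$. We may assume that $G$ has infinitely many characters. Then so does every open subgroup. By 1.2.2(iii), no quasi-étale cover of $R$ is rational.

Let $\chi_1,\dots,\chi_j$ be distinct characters with nonzero $H^1$. Let $H$ be the intersection of their kernels, with cover $S$. The group $G/H$ is abelian of order prime to $p$, so Shapiro's lemma gives $\dim H^1(H,\mathbb F_p)\ge j$. Hence there is a quasi-étale Galois cover $S\subseteq S'$ with group $\Gamma=(\mathbb Z/p)^j$. By tameness, the inertia groups of $\Gamma$ at the valuations of log discrepancy zero are trivial.

If $S'$ is simple elliptic, then $\Gamma$ acts faithfully on the elliptic curve. It contains at most $p$ translations, so $|\Gamma|\le24p$.

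If $S'$ is a cusp, blow up all nodes until the cycle has at least three components. The new components also have log discrepancy zero. The kernel of the action of $\Gamma$ on the dual graph acts faithfully on a projective line and fixes two points. It is a $p$-subgroup of $K^\times$, hence trivial. So $\Gamma$ embeds in a dihedral group, and $j\le2$.

In both cases $j$ is bounded. ∎

**Corollary 6.1.2.** *Let $R$ be a two-dimensional domain of finite type over $K$. Suppose that $R$ has a finite normal extension domain each of whose singularities is log canonical or has finite local fundamental group. Then $I^*=I^+$ for all ideals of $R$.*

*Proof.* A finite group has only finitely many characters. Now apply 6.1.1 and 5.2.3, and descend along the finite extension. ∎

### 6.2. A numerical criterion for graded rings

Let $R$ be a normal two-dimensional $\mathbb N$-graded domain of finite type over $R_0=K$. By Demazure's theorem [De], after rescaling the grading,
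$$R=\bigoplus_{n\ge0}H^0(C,\mathcal O_C(\lfloor nD\rfloor)),\qquad D=\sum_i\frac{a_i}{n_i}P_i .$$
Here $C$ is a smooth projective curve of genus $g$, the divisor $D$ has positive degree, and the fractions are in lowest terms. Let $m_i$ be the prime-to-$p$ part of $n_i$, and put
$$\kappa(R)=2g-2+\sum_i\Bigl(1-\frac1{m_i}\Bigr).$$

**Lemma 6.2.1.** *Suppose that $g\ge1$, or that at least three of the $m_i$ exceed $1$. Then $C$ has a Galois cover with ramification index $m_i$ over each $P_i$ and no other ramification.*

*Proof.* By Abhyankar's lemma we may take composita and Galois closures. So for each $i$ with $m_i>1$ it suffices to find a tame cover which attains the index $m_i$ over $P_i$, and all of whose indices divide the prescribed ones.

For $g\geq1$, take a nontrivial connected étale cover and two points $Q,Q'$ above $P_i$. An $m_i$-th root of $\mathcal O(Q-Q')$ defines the required cyclic cover.

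For $g=0$, move $P_i$ and two other points with $m_j>1$ to $0,\infty,1$. Choose $\overline{\mathbb Q}_\ell$-valued multiplicative characters $\alpha,\beta,\gamma$ of a finite field whose orders are the three indices. If $\gamma=\alpha^{\pm1}\beta^{\pm1}$ for some choice of signs, a Kummer cover works.

Otherwise enlarge the field and choose $\rho$ with $\rho^2\beta=\alpha\gamma$. The pairs $(1,\alpha)$ and $(\rho,\rho\beta)$ are then disjoint. By [Ka2, Theorem 8.4.2] they define a tame hypergeometric local system of rank two on $\mathbb P^1\setminus\{0,\infty,1\}$. Up to inversion, its local monodromies are $1\oplus\alpha$, $\rho\oplus\rho\beta$ and $1\oplus\gamma$. Their images in $\mathrm{PGL}_2$ have the required orders. Take a finite quotient of the profinite projective monodromy group in which these three finite groups embed. ∎

**Theorem 6.2.2.** *For $R$ as above, $I^*=I^+$ holds for all ideals if and only if $K=\mathbb F$ or $\kappa(R)\le0$.*

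*Proof.* By 5.2.3 we may assume that $K\neq\mathbb F$. The only possible singular point is the vertex. The ring $R$ is purely inseparable over its Veronese subring of order $q$, so the two rings have the same local fundamental group. We may therefore replace $D$ by $qD$ and assume that $n_i=m_i$.

If $g=0$ and at most two $m_i$ exceed $1$, then $\kappa(R)<0$ and $R$ is toric, hence log canonical.

Otherwise, let $\rho:C'\to C$ be the cover of 6.2.1, with group $\Gamma$. The divisor $\rho^*D$ is integral, and its section ring $R'$ has ring of invariants $R$. Since $a_i$ is prime to $m_i$, the inertia group at a point above $P_i$ acts faithfully on the fibre of $\mathcal O(\rho^*D)$. Thus $\Gamma$ acts freely away from the vertex, and $R'$ is quasi-étale over $R$. The Hurwitz formula gives
$$2g(C')-2=|\Gamma|\,\kappa(R).$$

If $\kappa(R)\le0$, then $R'$ is a cone over a rational or elliptic curve. It is log canonical, and 6.1.2 applies. If $\kappa(R)>0$, then the resolution of $R'$ has the exceptional curve $C'$, of genus at least two. The vertex of $R$ is then not elementary by 4.1.1, and 5.2.3 applies. ∎

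**Example 6.2.3.** Let $K\ne\mathbb F$. In the homogeneous coordinate ring of a smooth plane curve, tight closure equals plus closure for all ideals exactly when the degree is at most three.

For $K[x,y,z]/(x^2+y^3+z^7)$ we have $g=0$ and denominators $2,3,7$. So $\kappa=1/42$ unless $p\in\{2,3,7\}$, and in those three cases $\kappa<0$. Equality therefore holds for all ideals exactly in the characteristics $2$, $3$ and $7$.

### 6.3. Reduction from characteristic zero

**Corollary 6.3.1.** *Let $P$ be a point of a normal complex algebraic surface $X$, and choose a model of $(X,P)$ over a finitely generated subring $B\subseteq\mathbb C$. After inverting a nonzero element of $B$, the following holds for every homomorphism $B\to K$ with $K\ne\mathbb F$. The local ring of $X_K$ at $P_K$ satisfies $I^*=I^+$ for all ideals if and only if $X$ is log canonical at $P$.*

*Proof.* If $(X,P)$ is log canonical, then so are its general reductions, as one sees by spreading out a resolution. Apply 6.1.1 and 5.2.2.

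Suppose that $(X,P)$ is not log canonical. In characteristic zero, none of its quasi-étale covers is log canonical either. A complex surface singularity with finite or solvable local fundamental group is log canonical [Wa, §2]. Hence the fundamental group of the link is not virtually solvable.

The link is an irreducible graph manifold [Ne]. So it is Seifert fibred over a hyperbolic orbifold, or it contains an incompressible torus and is not finitely covered by a torus bundle. In both cases it has finite covers with arbitrarily large first Betti number; the second case is the theorem of [Lu].

The first Betti number of a link is $b+2\sum g_i$, in the notation of 4.1. We therefore obtain a quasi-étale cover with $h\ge2$, defined over an étale neighbourhood of $P$. Spread out this cover and its resolution. By 4.1.1 the general reductions are not elementary, and 5.2.2 gives a primary counterexample. ∎

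**Remark 6.3.2.** For a general singularity in small characteristic, the criterion of 5.2.3 involves wildly ramified covers. We do not reduce it to a condition on the dual graph, and we do not know whether the converse of 4.1.1 holds.
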